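\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\risk}{\mathcal{R}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\begin{center}
{\bf\large On estimation of the noise variance in high-dimensional nonlinear principal component analysis}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine how accurately the noise variance can be estimated when high-dimensional data lie near a curved set. The signal is an unknown function, of smoothness $\beta$, of $d$ unobserved variables, and the dimension $p$ is proportional to the sample size. We prove that the minimax rate is $(\log p/p^2)^{2\beta/(4\beta+d)}$ if $d<4\beta$ and $p^{-2\beta/d}$ if $d>4\beta$, and we give estimators that attain it. Two applications follow. First, the best error exponent for functions of the sample eigenvalues is $2\beta/(2\beta+d)$. Hence the residual variance of PCA and all its spectral corrections lose a power of $p$, for every $\beta$ and $d$. Second, we give polynomial-time estimators whose exponents no polynomial of low degree can improve. These exponents fall short of the minimax one exactly when $d<4\beta$. The main lower bounds come from two cluster models that have different noise variances and the same moments up to a prescribed order.
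\end{abstract}

\section{Introduction}

Principal component analysis (PCA) separates data into a low-dimensional signal and noise. The noise variance is needed to choose the number of components, to shrink them and to test the fit. In probabilistic PCA (Tipping and Bishop, 1999) the signal lies in a linear subspace of dimension $m$. Let $\lambda_{n,1}\ge\dots\ge\lambda_{n,p}$ be the eigenvalues of the sample covariance matrix $S_n$ of $n$ observations in $\R^p$, centred and with divisor $n-1$. The usual estimator is
\begin{equation}\label{pca}
\widehat\sigma_m^2=\frac1{p-m}\sum_{i>m}\lambda_{n,i}.
\end{equation}
For fixed $m$ and $p$ proportional to $n$, Passemier, Li and Yao (2013) identified its bias and obtained a corrected estimator that is asymptotically normal at rate $1/p$. Other estimators based on the eigenvalues are due to Kritchman and Nadler (2008) and Ulfarsson and Solo (2008).

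The reason for using such models is that the data depend on few underlying variables. That dependence need not be linear. We therefore consider the nonlinear factor model
\begin{equation}\label{model}
x_i=F(u_i)+\sigma e_i,\qquad i=1,\dots,n.
\end{equation}
The points $u_i\in[0,1]^d$ are unobserved, the map $F:[0,1]^d\to\R^p$ is unknown, and the $e_i$ are independent $\mathcal N(0,I_p)$ vectors. The signal may now have full rank, with many components too weak to stand out from the noise. We ask what accuracy is then possible for $\sigma^2$, and whether PCA attains it.

Nonlinear factor models are reviewed by Yalcin and Amemiya (2001). Recovery of the signal in such models is studied by Chatterjee (2015), Gao, Lu and Zhou (2015) and Feng (2023). The noise variance has been studied mainly when $p=1$ and the $u_i$ are observed. On a grid the rate is then $n^{-2\beta/d}\vee n^{-1/2}$ (Munk et al., 2005; Cai, Levine and Wang, 2009). Random designs are treated by Shen et al.\ (2020) and Aronow and Lopatto (2026). Shen (2026) estimates the noise level from a single high-dimensional observation. To our knowledge the minimax rate in (\ref{model}) was not known.

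The work closest to ours in method concerns Gaussian mixtures. For a fixed large number $k$ of clusters, Lesieur et al.\ (2016) predicted, and Banks et al.\ (2018) proved, that detection becomes possible at a signal strength of order $\sqrt{k\log k}$, whereas PCA needs order $k$. Even, Giraud and Verzelen (2024) give low-degree lower bounds for clustering.

The main aim of this paper is to find the minimax rate for $\sigma^2$, including its logarithmic factor. Here $k$ must grow like a power of $p$, and a comparison with pure noise no longer gives the answer. Indeed, at the critical strength the clusters shift the sum of squared inner products between observations by about $\log k$ standard deviations. We compare two cluster models instead. Their inner products have the same joint moments up to a high order, but their noise variances differ. We then show that this agreement, together with a crude second moment bound, makes the two models close in total variation.

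Several tools are borrowed. Moment matching goes back to Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011). The bound on polynomials through a ratio of generating functions is a form of the method of Schramm and Wein (2022) and Rush et al.\ (2023). Hsieh et al.\ (2026) pass from low-degree bounds to total variation in other settings, where one of the two laws is pure noise.

Section 2 states the main result. Section 3 applies our methods to estimators based on sample eigenvalues, and Section 4 to estimation in polynomial time. All proofs are in Section 5, and Section 6 concludes.

\section{Main results}

Throughout, $p/n\to\gamma\in(0,\infty)$, and $\beta>0$, $L>0$ and $d\ge1$ are fixed. Put
\[
D=d/\beta,\qquad \ell=\lceil\beta\rceil-1,\qquad q=\binom{\ell+d}{d}.
\]
For $y\in\R^p$ let $|y|=\|y\|/\sqrt p$. We assume that, in the norm $|\cdot|$, the partial derivatives of $F$ of orders $0,\dots,\ell$ are bounded by $L$, and that those of order $\ell$ are H\"older continuous with exponent $\beta-\ell$ and constant $L$. This holds if each coordinate of $F$ lies in the usual H\"older ball. The points $u_i$ are arbitrary.

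Write (\ref{model}) as $X=M+\sigma E$, with $n\times p$ matrices. Let $\mathcal M$ be the set of signal matrices that arise in this way. The risk of an estimator is
\[
\risk(\widehat\sigma^2)=\sup_{M\in\mathcal M,\ 1\le\sigma^2\le2}\big\{\E(\widehat\sigma^2-\sigma^2)^2\big\}^{1/2}.
\]
Constants $c,C$ and the symbols $O$ and $\asymp$ may depend on $\beta,d,L,\gamma$ and, where it appears, $\varepsilon$. All statements are for large $p$.

We use two estimators. For the first, divide $[0,1]^d$ into $k=K^d$ equal cubes. Given $u=(u_1,\dots,u_n)$, let $V(u)\subset\R^n$ consist of the vectors $(P(u_i))_{i\le n}$, where $P$ is a polynomial of degree at most $\ell$ on each cube. Then $\dim V(u)\le qk$. Let $\mathcal V$ be the family of spaces $V(u)$ obtained when each $u_i$ ranges over the centres of the grid cubes of side $K^{-(\ell+1)}$. With $P_V$ the orthogonal projector onto $V$, define
\begin{equation}\label{star}
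\widehat\sigma_*^2=\min_{V\in\mathcal V}s^2(V),\qquad s^2(V)=\frac{\|(I-P_V)X\|_F^2}{(n-\dim V)\,p}.
\end{equation}
Like (\ref{pca}), this is a smallest residual variance, but the minimum is over far fewer subspaces.

The second estimator looks for $q+1$ observations that are nearly linearly dependent. With $X_I$ the rows of $X$ indexed by $I$, put
\begin{equation}\label{loc}
\widehat\sigma^2_{\rm loc}=\min_{\#I=q+1}\lambda_{\min}(X_IX_I'/p).
\end{equation}
Both estimators are truncated to $[1,2]$.

\begin{theorem}\label{T1}
Let $\risk^*$ be the infimum of $\risk(\widehat\sigma^2)$ over all estimators.
\begin{enumerate}
\item[(i)] If $D<4$, then
\[
\risk^*\asymp\Big(\frac{\log p}{p^2}\Big)^{2/(4+D)}.
\]
The rate is attained by $\widehat\sigma^2_*$ with $k\asymp(p^2/\log p)^{D/(4+D)}$.
\item[(ii)] If $D>4$, then $\risk^*\asymp p^{-2/D}$. The rate is attained by $\widehat\sigma^2_{\rm loc}$.
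\item[(iii)] If $D=4$, then $c\,p^{-1/2}\le\risk^*\le C\,p^{-1/2}(\log p)^{1/4}$.
\end{enumerate}
\end{theorem}

The rate $1/p$ of the linear model is thus unattainable at every finite smoothness, although the exponent tends to $1$ as $\beta\to\infty$. Part (i) also holds when the $u_i$ are independent draws from an unknown distribution, because the priors in its proof are of that form.

\section{Application to estimators based on sample eigenvalues}

Call an estimator \emph{spectral} if it is a function of the eigenvalues of $S_n$. This class contains (\ref{pca}) with $m$ chosen from the eigenvalues. It also contains the corrected estimator of Passemier, Li and Yao and the other two eigenvalue estimators cited in the Introduction.

\begin{theorem}\label{T2}
For $m=qK^d\asymp p^{D/(2+D)}$ we have $\risk(\widehat\sigma^2_m)\le Cp^{-2/(2+D)}$. Conversely, for every $\varepsilon\in(0,1)$, every spectral estimator has risk at least $c\,p^{-2/(2+D)-\varepsilon}$.
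\end{theorem}

The exponent $2/(2+D)$ is smaller than the minimax exponent for every $D$. In the nonlinear model, therefore, no bias correction computed from the eigenvalues improves the exponent of PCA, while estimators that use the individual observations do.

\section{Application to estimation in polynomial time}

The minimum in (\ref{star}) is over exponentially many subspaces. In contrast, (\ref{pca}) and (\ref{loc}) can be computed in polynomial time. The next result compares them with all polynomials of moderate degree in the entries of $X$. Lower bounds for this class are a standard form of evidence of computational hardness (Kunisky, Wein and Bandeira, 2019; Schramm and Wein, 2022).

\begin{theorem}\label{T3}
For every $D$,
\begin{equation}\label{locrisk}
\risk(\widehat\sigma^2_{\rm loc})\le C\big\{(\log p/p)^{1/2}+p^{-2/D}\big\}.
\end{equation}
Let $b=\max\{2/(2+D),1/2\}$ and $\varepsilon\in(0,1)$. Every polynomial in $X$ of degree at most $p^{\varepsilon/20}$ has risk at least $c\,p^{-b-\varepsilon}$.
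\end{theorem}

Table 1 collects the exponents. For a Lipschitz signal with three latent variables, the minimax exponent is $4/7$, the local estimator achieves $1/2$, and spectral estimators achieve $2/5$.

\begin{table}[!ht]
\centering\small
\caption{Exponents $a$ in the risk $p^{-a+o(1)}$. In the second row the upper bounds are for polynomial-time estimators and the lower bounds are for low-degree polynomials.}
\begin{tabular}{|l|ccc|}
\hline
 & $D\le2$ & $2\le D\le4$ & $D\ge4$\\
\hline
All estimators & $4/(4+D)$ & $4/(4+D)$ & $2/D$\\
Polynomial time, low degree & $2/(2+D)$ & $1/2$ & $2/D$\\
Spectral estimators & $2/(2+D)$ & $2/(2+D)$ & $2/(2+D)$\\
\hline
\end{tabular}
\end{table}

\section{Proofs}

\subsection{Useful results}

We use three standard facts.
\begin{itemize}
\item $\P(|\chi^2_r-r|>2\sqrt{rx}+2x)\le2e^{-x}$ (Laurent and Massart, 2000).
\item An $n\times p$ matrix of independent standard normal variables, or of independent random signs, has operator norm at most $C(\sqrt n+\sqrt p+x)$ with probability at least $1-2e^{-x^2}$ (Vershynin, 2018, Theorem 4.4.5).
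\item A polynomial $g$ of degree $r$ in Gaussian variables satisfies $(\E g^4)^{1/2}\le3^r\,\E g^2$ (Janson, 1997, Chapter 5).
\end{itemize}

\begin{lemma}\label{holder}
(a) For each $M\in\mathcal M$ there is $V\in\mathcal V$ with $\|(I-P_V)M\|_F^2\le Cnp\,k^{-2/D}$.

(b) There is $c_0>0$ such that $\mathcal M$ contains every matrix with at most $r$ distinct rows, each satisfying $|\cdot|^2\le c_0r^{-2/D}$.
\end{lemma}

\begin{proof}
(a) Moving $u_i$ to the nearest grid centre changes $F(u_i)$ by at most $CK^{-(\ell+1)\min(\beta,1)}\le CK^{-\beta}$. On each of the $k$ cubes, $F$ is within $CK^{-\beta}$ of its Taylor polynomial. Finally $K^{-2\beta}=k^{-2/D}$.

(b) Let $K=\lceil r^{1/d}\rceil$. Give each distinct row $\xi_a$ its own cube of side $1/K$, with centre $w_a$. Put $F(u)=\sum_a\xi_a\psi(K(u-w_a))$, where $\psi$ is smooth, is supported inside $(-\frac12,\frac12)^d$ and has $\psi(0)=1$. The H\"older norm of $F$ is at most $CK^\beta\max_a|\xi_a|$. Place each $u_i$ at the appropriate centre.
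\end{proof}

\begin{lemma}\label{two}
Consider two priors on $(M,\sigma^2)$, each concentrated on $\mathcal M\times[1,2]$ with probability tending to one. Suppose that, with probability tending to one, they place $\sigma^2$ in two sets at distance at least $\delta$. If the total variation distance between the two laws of a statistic $T(X)$ tends to zero, then every function of $T$ has risk at least $\delta/4$.
\end{lemma}

\begin{proof}
Decide between the priors according to which set is nearer to the estimate. The two error probabilities sum to at least $1-o(1)$. Under one of the priors, the estimation error is therefore at least $\delta/2$ with probability at least $1/2-o(1)$.
\end{proof}

For a power series $G(t)=\sum_\alpha G_\alpha t^\alpha$ in the entries of $t\in\R^{n\times p}$, define the Fock norm by $\|G\|^2=\sum_\alpha\alpha!\,G_\alpha^2$. Let $\varphi_\tau$ be the density of a matrix with independent $\mathcal N(0,\tau)$ entries.

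\begin{lemma}\label{fock}
(a) If $G$ and $H$ are homogeneous of degrees $r$ and $s$, then $\|GH\|^2\le\binom{r+s}{r}\|G\|^2\|H\|^2$.

(b) If $\tau\ge1$ and $\|G\|<\infty$, then $G(-\partial)\varphi_\tau$ converges in $L^1$. Its $L^1$ norm is at most $\|G\|$, and its Fourier transform is $G(i\omega)e^{-\tau\|\omega\|_F^2/2}$.

(c) For symmetric $n\times n$ matrices $A,\widetilde A$ of operator norm less than one,
\[
\big\langle e^{\tr(t'At)/2},\,e^{\tr(t'\widetilde At)/2}\big\rangle=\det(I-A\widetilde A)^{-p/2}.
\]
\end{lemma}

\begin{proof}
(a) If $G(t)=\langle T,t^{\otimes r}\rangle$ with $T$ symmetric, then $\|G\|^2=r!\|T\|^2$. Symmetrization does not increase the norm of a tensor.

(b) The functions $(-\partial)^\alpha\varphi_\tau/\varphi_\tau$ are orthogonal in $L^2(\varphi_\tau)$, with squared norms $\alpha!\,\tau^{-|\alpha|}$. Apply the Cauchy--Schwarz inequality, and take Fourier transforms term by term.

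(c) We have $\langle e^{\langle y,t\rangle},e^{\langle z,t\rangle}\rangle=e^{\langle y,z\rangle}$. For $A,\widetilde A\succeq0$, average this over independent $y,z$ with independent $\mathcal N(0,A)$ and $\mathcal N(0,\widetilde A)$ columns. The general case follows by analytic continuation.
\end{proof}

\subsection{Two cluster models with the same low-order moments}

Multigraphs have no loops. For a multigraph $G$ on $N$ vertices and a finitely supported measure $\mu$ on a Euclidean space, put
\[
m_G(\mu)=\int\prod_{ij\in G}\langle z_i,z_j\rangle\,d\mu(z_1)\cdots d\mu(z_N),
\]
where the product is over the edges, with multiplicity. The lemma and the two propositions of this subsection are proved in Subsection 5.6.

\begin{lemma}\label{spheres}
For every $J$ there are finitely supported probability measures $\mu_0,\mu_1$, carried by spheres of squared radii $h_0<h_1=1$ in some $\R^r$, such that $m_G(\mu_0)=m_G(\mu_1)$ for every connected $G$ with at most $J$ edges.
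\end{lemma}

Fix $J$, an integer $k\ge1$ and $v\in(0,1]$. For $\theta\in\{0,1\}$ define a prior as follows. Independently for each $i$, draw a label $a_i$ uniform on $\{1,\dots,k\}$, a random sign $\epsilon_i$ and a point $\zeta_i\sim\mu_\theta$. Let $z_i\in(\R^r)^k$ have $\epsilon_i\zeta_i$ in block $a_i$ and zeros elsewhere. Let $\Xi$ be an independent $p\times kr$ standard normal matrix. The $i$th row of $M$ is $\sqrt v\,\Xi z_i$, and
\[
\sigma^2=\sigma_\theta^2=2-vh_\theta .
\]
Write $\P_\theta$ for the resulting law. The two noise variances differ by $(1-h_0)v$.

Given $\Xi$, the rows have at most $C_Jk$ possible values. Let $\mathcal B$ be the event that one of these has $|\cdot|^2>2v$. It depends only on $\Xi$, and $\P_\theta(\mathcal B)\le C_Jk\,e^{-p/8}$. By Lemma \ref{holder}(b), there is $c_J>0$ such that
\begin{equation}\label{inclass}
M\in\mathcal M\ \text{ outside }\mathcal B,\qquad\text{provided that } v\le c_Jk^{-2/D}.
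\end{equation}

Put $\Gamma_{ij}=\langle z_i,z_j\rangle$, and $g_{ij}(t)=\langle t_i,t_j\rangle$ for the rows $t_i$ of $t$. Since $\sigma_\theta^2+vh_\theta=2$,
\begin{equation}\label{mgf}
\E_\theta e^{\langle t,X\rangle}=e^{\|t\|_F^2}\,\Phi_\theta(t),\qquad
\Phi_\theta(t)=\E_\theta\exp\Big\{v\sum_{i<j}\Gamma_{ij}g_{ij}(t)\Big\}.
\end{equation}
Expand $\Phi_1/\Phi_0=\sum_{j\ge0}R_j$ as a formal power series, with $R_0=1$ and $R_j$ homogeneous of degree $2j$.

\begin{proposition}\label{low}
Let $\varepsilon\in(0,1)$, $J\ge4/\varepsilon$ and $k\le p$. Suppose that
\[
\rho:=v\sqrt p\,\max(1,\sqrt n/k)=O(p^{-\varepsilon}).
\]
Then $\|R_j\|\le(Cp^{-\varepsilon/2})^j$ for $1\le j\le p^{\varepsilon/20}$.
\end{proposition}

\begin{proposition}\label{tv}
Let $p^{3\varepsilon}\le k\le p^{1-3\varepsilon}$ with $\varepsilon>0$, and let $J\ge4/\varepsilon$. Put $v=c_1\sqrt{k\log k}/p$, where $c_1>0$ is fixed and $128c_1^2n/p\le1$. Then the total variation distance between the laws of $X$ under $\P_0$ and $\P_1$ tends to zero.
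\end{proposition}

\subsection{Proof of Theorem 1}

\noindent{\bf Upper bounds.} Let $D\le4$ and $k\asymp(p^2/\log p)^{D/(4+D)}$, so that $qk\le n/2$. For $V\in\mathcal V$ put $W_V=(I-P_V)M$ and $r=\dim V$. Then
\[
(n-r)p\,s^2(V)=\|W_V\|_F^2+2\sigma\langle W_V,E\rangle+\sigma^2\big(\|E\|_F^2-\|P_VE\|_F^2\big).
\]
The family $\mathcal V$ has at most $k^{(\ell+1)n}$ members. Let $x=(\ell+1)n\log k+2\log p$. With probability at least $1-6p^{-2}$, we have $|\,\|E\|_F^2-np|\le C\sqrt{np\log p}$ and, for all $V\in\mathcal V$,
\[
|\langle W_V,E\rangle|\le\|W_V\|_F\sqrt{2x},\qquad
\big|\,\|P_VE\|_F^2-rp\,\big|\le2\sqrt{rpx}+2x .
\]
Since $2\sigma\|W_V\|_F\sqrt{2x}\le\|W_V\|_F^2+2\sigma^2x$, on this event
\[
-C\Delta\le s^2(V)-\sigma^2\le C\Delta+\frac{4\|W_V\|_F^2}{np},\qquad
\Delta=\frac{\sqrt{k\log k}+\log p}{p}.
\]
Minimize over $V$ and use Lemma \ref{holder}(a). Because of the truncation, the exceptional event adds only $O(1/p)$ to the risk. Hence $\risk(\widehat\sigma_*^2)\le C(\Delta+k^{-2/D})$, which gives the upper bounds in (i) and (iii). The upper bound in (ii) follows from (\ref{locrisk}), proved in Subsection 5.5.

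\medskip
\noindent{\bf Lower bound for $D\ge4$.} Let $v=\min(1,c_0/2)\,n^{-2/D}$. Under the first prior, $M=0$ and $\sigma^2=1+v$. Under the second, $M$ has independent $\mathcal N(0,v)$ entries and $\sigma^2=1$. The two laws of $X$ coincide. By Lemma \ref{holder}(b) with $r=n$, the second prior lies in $\mathcal M$ with probability tending to one. Lemma \ref{two} gives $\risk^*\ge v/4$.

\medskip
\noindent{\bf Lower bound for $D<4$.} Take $k=\lfloor(p^2/\log p)^{D/(4+D)}\rfloor$. Since $0<2D/(4+D)<1$, there is $\varepsilon>0$ with $p^{3\varepsilon}\le k\le p^{1-3\varepsilon}$. Let $J=\lceil4/\varepsilon\rceil$. We have
\[
\sqrt{k\log k}/p\asymp k^{-2/D}\asymp(\log p/p^2)^{2/(4+D)} .
\]
For $c_1$ small enough, the value of $v$ in Proposition \ref{tv} therefore satisfies the condition in (\ref{inclass}). That proposition and Lemma \ref{two} give $\risk^*\ge(1-h_0)v/4$. \qed

\subsection{Proof of Theorem 2}

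Let $O$ be an $(n-1)\times n$ matrix whose rows form an orthonormal basis of $(1,\dots,1)^\perp$. Then $(n-1)S_n=(OX)'(OX)$, and $OE$ is standard normal.

\medskip
\noindent{\bf Upper bound.} By Lemma \ref{holder}(a), $OM=M_0+W$ with $\operatorname{rank}M_0\le m$ and $\|W\|_F^2\le Cp^2m^{-2/D}$. Put $Y=W+\sigma OE$. The quantity $T=(n-1)(p-m)\widehat\sigma_m^2$ is the squared Frobenius distance from $M_0+Y$ to the matrices of rank at most $m$. It is at most $\|Y\|_F^2$, and at least the squared distance from $Y$ to the matrices of rank at most $2m$. Hence
\[
\|Y\|_F^2-2\|W\|_F^2-4m\sigma^2\|E\|_\op^2\le T\le\|Y\|_F^2 .
\]
The $L^2$ norm of $\|Y\|_F^2-\sigma^2(n-1)p$ is $O(\|W\|_F^2+p)$, and that of $\|E\|_\op^2$ is $O(p)$. Thus $\risk(\widehat\sigma_m^2)\le C(m^{-2/D}+m/p)$, as required.

\medskip
\noindent{\bf Lower bound.} Let $k=\lfloor p^{D/(2+D)}\rfloor$, $s=p^{-1-\varepsilon}$ and $J=\lceil1/\varepsilon\rceil+1$. There are finitely supported laws $\pi_0,\pi_1$ on $[0,1]$ with different means and equal moments of orders $2,\dots,J$. To see this, take a signed measure on $J+1$ points that integrates $\eta$ to one and $1,\eta^2,\dots,\eta^J$ to zero, and normalize its positive and negative parts.

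For $a\le k$, draw independently $\eta_a\sim\pi_\theta$ and vectors of random signs $y_a\in\R^{n-1}$, $w_a\in\R^p$. Put
\[
M^\circ=\sum_{a\le k}\sqrt{s\eta_a}\,y_aw_a',\qquad\sigma^2=2-s\sum_{a\le k}\eta_a .
\]
By the law of large numbers, the two priors separate $\sigma^2$ by $c\,ks\asymp p^{-2/(2+D)-\varepsilon}$.

With probability tending to one, the singular values $\tau_1,\dots,\tau_k$ of $M^\circ$ are at most $Cp\sqrt s$. Let $N=\lfloor n/2k\rfloor$, and let $\xi_a$ be $\tau_a/\sqrt{2N}$ times the $a$th coordinate vector of $\R^p$. Let $M$ have $N$ rows equal to $\xi_a$ and $N$ rows equal to $-\xi_a$ for each $a$, and zero rows otherwise. Then $|\xi_a|^2\le Cks=o(k^{-2/D})$, so $M\in\mathcal M$. Moreover $OM$ and $M^\circ$ have the same singular values. By orthogonal invariance, the singular values of $OX$ are distributed as those of $X^\circ=M^\circ+\sigma OE$. By Lemma \ref{two}, it suffices to show that the two laws of $X^\circ$ are close.

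With independent standard normal matrices $E_0,\dots,E_k$, the matrix $X^\circ$ is distributed as
\[
\sqrt{2-ks}\,E_0+\sum_{a\le k}Y_a,\qquad Y_a=\sqrt{s\eta_a}\,y_aw_a'+\sqrt{s(1-\eta_a)}\,E_a .
\]
The density of $\sqrt{2-ks}\,E_0+Y_a$ is $G_\theta(-\partial)\varphi_{2-ks+s}$, where now $t\in\R^{(n-1)\times p}$ and
\[
G_\theta(t)=\E\exp\{\sqrt{s\eta}\,y'tw-s\eta\|t\|_F^2/2\}=\sum_{j\ge0}s^j\,\E_{\pi_\theta}(\eta^j)\,H_j(t),
\]
\[
H_j(t)=\sum_{i+l=j}\frac{\E(y'tw)^{2i}}{(2i)!}\cdot\frac{(-\|t\|_F^2/2)^l}{l!}.
\]
Note that $H_1=0$. With independent copies $\tilde y,\tilde w$, the squared Fock norm of the first factor is
\[
\frac{\E(\langle y,\tilde y\rangle\langle w,\tilde w\rangle)^{2i}}{(2i)!}\le\frac{\{(2i-1)!!\}^2(np)^i}{(2i)!}\le(np)^i .
\]
By Lemma \ref{fock}(c), that of the second is the coefficient of $x^l$ in $(1-x)^{-(n-1)p/2}$, which is at most $(np)^l$. Lemma \ref{fock}(a) gives $\|H_j\|\le(j+1)(2\sqrt{np})^j$. Therefore
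\[
\|G_1-G_0\|\le\sum_{j>J}(j+1)(2s\sqrt{np})^j=O(p^{-\varepsilon J})=O(1/p).
\]
Change the laws of $Y_1,\dots,Y_k$ one at a time. By Lemma \ref{fock}(b), the total variation distance is $O(k/p)=o(1)$. \qed

\subsection{Proof of Theorem 3}

\noindent{\bf Upper bound.} Let $\Pi_I$ project onto the row space of $M_I$. The variable $\|E_I\Pi_I\|_F^2$ is chi-squared with at most $(q+1)^2$ degrees of freedom. By a union bound, with probability $1-O(p^{-2})$ all sets $I$ of size $q+1$ satisfy
\[
\|E_I\Pi_I\|_F^2\le C\log p,\qquad\|E_IE_I'/p-I_{q+1}\|_\op\le C\sqrt{\log p/p}.
\]
For a unit vector $w$ we have $2\sigma|w'M_IE_I'w|\le\|M_I'w\|^2+\sigma^2\|E_I\Pi_I\|_F^2$. On the above event, for all $I$ and $w$,
\[
-C\sqrt{\log p/p}\le|X_I'w|^2-\sigma^2\le2|M_I'w|^2+C\sqrt{\log p/p}.
\]
Let $K$ be the largest integer with $qK^d<n$. One of the $K^d$ cubes contains $q+1$ of the points $u_i$; let $I$ index them. Polynomials of degree at most $\ell$ form a space of dimension $q$, so some unit vector $w$ has $\sum_{i\in I}w_iP(u_i)=0$ for all of them. Taylor's formula gives $|M_I'w|^2\le CK^{-2\beta}\le Cp^{-2/D}$. This proves (\ref{locrisk}).

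\medskip
\noindent{\bf Lower bound.} Use the priors of Subsection 5.2 with
\[
k=\lfloor p^{1-b}\rfloor,\qquad v=p^{-b-\varepsilon},\qquad J=\lceil4/\varepsilon\rceil .
\]
Since $b\ge2/(2+D)$, the condition in (\ref{inclass}) holds. Since $b\ge1/2$, we have $\rho=O(vp/k)=O(p^{-\varepsilon})$.

Let $f$ be a polynomial of degree at most $p^{\varepsilon/20}$, and put $R^*=\sum_{j\le p^{\varepsilon/20}}R_j$. Proposition \ref{low} gives $\|R^*-1\|=o(1)$. By (\ref{mgf}), $\E_\theta f=\{\Phi_\theta(\partial)(f*\varphi_2)\}(0)$. As $\Phi_1$ and $R^*\Phi_0$ agree up to the degree of $f$, it follows that $\E_1f=\E_0\{R^*(\partial)f\}$.

Because $\sigma_0^2\ge1$, under $\P_0$ we can write $X=Y+Z$ with $Z$ standard normal and independent of $Y$. The Hermite expansion gives
\[
\operatorname{Var}(f\mid Y)=\sum_{\alpha\ne0}\{\E(\partial^\alpha f\mid Y)\}^2/\alpha! .
\]
By the Cauchy--Schwarz inequality,
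\begin{equation}\label{sep}
|\E_1f-\E_0f|\le\|R^*-1\|\,(\operatorname{Var}_0f)^{1/2}.
\end{equation}

Given the $z_i$, the error $f-\sigma_\theta^2$ is a polynomial in the Gaussian pair $(\Xi,E)$. The event $\mathcal B$ is independent of the $z_i$. Hence
\[
\E_\theta\{(f-\sigma_\theta^2)^2\mathbf 1_{\mathcal B}\}\le3^{\deg f}\,\P_\theta(\mathcal B)^{1/2}\,\E_\theta(f-\sigma_\theta^2)^2\le\tfrac12\E_\theta(f-\sigma_\theta^2)^2 .
\]
With (\ref{inclass}), this gives $\E_\theta(f-\sigma_\theta^2)^2\le2\risk(f)^2$ for both values of $\theta$. Now (\ref{sep}) yields $(1-h_0)v\le\{2\sqrt2+o(1)\}\risk(f)$. \qed

\subsection{Complementary proofs}

\subsubsection*{Proof of Lemma \ref{spheres}}

Let $\mathcal G$ be the set of connected multigraphs with at most $J$ edges, up to isomorphism. It includes the single vertex, for which $m_G(\mu)$ is the total mass. Put $\mathbf m(\mu)=(m_G(\mu))_{G\in\mathcal G}$.

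We claim that the vectors $\mathbf m(\mu)$ span $\R^{\mathcal G}$ as $\mu$ ranges over the finitely supported positive measures on the unit sphere of $\R^{J+1}$. Suppose that $\sum_Gc_Gm_G(\mu)=0$ for all such $\mu$. For $N\le J+1$, take $\mu=\sum_{i\le N}x_i\delta_{z_i}$ and extract the coefficient of $x_1\cdots x_N$. This gives
\[
\sum_{G\text{ with }N\text{ vertices}}c_G\sum_{\pi\in\mathfrak S_N}\ \prod_{ij\in G}\langle z_{\pi(i)},z_{\pi(j)}\rangle=0 .
\]
The inner products $(\langle z_i,z_j\rangle)_{i<j}$ of $N$ unit vectors fill a neighbourhood of zero. Non-isomorphic multigraphs contribute different monomials in them. So every $c_G$ vanishes, and the claim holds.

Rational points are dense on the sphere. We can therefore choose measures $\nu_l$ with rational atoms and masses such that the vectors $\mathbf m(\nu_l)$ form a basis of $\R^{\mathcal G}$. Let $\nu_l^h$ be the image of $\nu_l$ under $z\mapsto\sqrt h\,z$. If $G$ has $j$ edges, then $m_G(\nu_l^h)=h^jm_G(\nu_l)$. For rational $h<1$ close to one,
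\[
\sum_l\mathbf m(\nu_l^h)=\sum_l\alpha_l\,\mathbf m(\nu_l),
\]
where the $\alpha_l$ are rational and close to one, hence positive. Let $Q$ be their common denominator.

Since the graphs in $\mathcal G$ are connected, $\mathbf m$ is additive over measures carried by mutually orthogonal subspaces. Let $\mu_0$ be the sum of $Q$ copies of each $\nu_l^h$, all placed in orthogonal subspaces. Let $\mu_1$ be formed in the same way from $Q\alpha_l$ copies of each $\nu_l$. Then $\mathbf m(\mu_0)=\mathbf m(\mu_1)$. In particular the masses agree, and we divide both measures by this mass. \qed

\subsubsection*{Proof of Proposition \ref{low}}

The moment $\E_\theta\prod_{ij\in G}\Gamma_{ij}$ factors over the components of $G$. For connected $G$ on $N$ vertices it equals $k^{1-N}m_G(\mu_\theta)$ if all degrees are even, and zero otherwise. By Lemma \ref{spheres}, the joint moments of $(\Gamma_{ij})_{i<j}$ under the two priors agree up to order $J$. So do the joint cumulants $\kappa_G^\theta$. Hence
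\[
\log\Phi_1-\log\Phi_0=\sum_{j>J}\Psi_j,\qquad
\Psi_j=v^j\sum_{G\text{ with }j\text{ edges}}\frac{\kappa^1_G-\kappa^0_G}{G!}\,g^G .
\]
Here $G$ runs over multigraphs on subsets of $\{1,\dots,n\}$ without isolated vertices, $g^G$ is the product of the $g_{il}$ over the edges, and $G!$ is the product of the factorials of the edge multiplicities.

By independence, $\kappa_G^\theta=0$ unless $G$ is connected. By sign symmetry, it is zero unless all degrees are even. The remaining graphs have $N$ vertices with $2\le N\le j$.

Define the rank of a multigraph as its number of vertices minus its number of components. We have $|\Gamma_{il}|\le\mathbf 1\{a_i=a_l\}$, so the moment of a multigraph of rank $r$ is at most $k^{-r}$ in absolute value. Rank is subadditive over partitions of the edge set. The moment--cumulant formula has at most $j^j$ terms, counted with multiplicity. Therefore
\[
|\kappa_G^\theta|\le j^jk^{1-N}.
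\]

Since $\|g_{il}\|^2=p$, Lemma \ref{fock}(a) gives $\|g^G\|\le\{(2j)!\,p^j\}^{1/2}\le(2j\sqrt p)^j$. A given vertex set carries at most $j^{2j}$ of the graphs. Terms with different vertex sets are orthogonal. Thus
\[
\|\Psi_j\|^2\le4(2j^4v\sqrt p)^{2j}\sum_{N=2}^jn^Nk^{2-2N}\le4jk^2(2j^4\rho)^{2j},
\]
and so $\|\Psi_j\|\le k(8j^4\rho)^j$.

Finally, $R_j=\sum_r\frac1{r!}\sum\Psi_{j_1}\cdots\Psi_{j_r}$, where the inner sum is over $j_1+\dots+j_r=j$ with each $j_i>J$. There are at most $2^j$ terms in all, and each has $r\le j/J$. By Lemma \ref{fock}(a),
\[
\|R_j\|\le2^j(2j)^jk^{j/J}(8j^4\rho)^j=(32j^5\rho\,k^{1/J})^j .
\]
The result follows, since $j^5\le p^{\varepsilon/4}$ and $k^{1/J}\le p^{\varepsilon/4}$. \qed

\subsubsection*{Proof of Proposition \ref{tv}}

Put $B=2n/k$, and let $\mathcal E$ be the event that no label is used more than $B$ times. Chernoff's bound gives $\P_\theta(\mathcal E^c)\le ke^{-n/(3k)}$. Define $\Phi_\theta^{\mathcal E}$ as in (\ref{mgf}), with $\mathbf 1_{\mathcal E}$ inserted in the expectation. A second subscript $j$ denotes the homogeneous part of degree $2j$.

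\medskip
\noindent{\bf A crude second moment bound.} We first show that
\begin{equation}\label{crude}
\|\Phi^{\mathcal E}_{\theta,j}\|\le\Lambda\,4^{-j}\quad\text{for all }j,\qquad\Lambda=\exp(C\log^2p).
\end{equation}
It suffices to show that $\Phi_\theta^{\mathcal E}$ has norm at most $\Lambda$ when $v$ is replaced by $w=4v$. Put $\lambda=pw^2$. The hypotheses give
\[
\lambda B\le\tfrac14\log k,\qquad wB\to0,\qquad\lambda\le p^{-2\varepsilon}.
\]
Let $\Gamma^\circ=\Gamma-h_\theta I$ be the off-diagonal part of $\Gamma$, and let a tilde mark an independent copy. On $\mathcal E$, the matrices $\Gamma$ and $\Gamma^\circ$ have operator norm at most $B$. By Lemma \ref{fock}(c), the squared norm that we must bound is
\[
\E\big\{\det(I-w^2\Gamma^\circ\widetilde\Gamma^\circ)^{-p/2}\,\mathbf 1_{\mathcal E\cap\widetilde{\mathcal E}}\big\}.
\]

If $\|T\|_\op\le1/2$, then $-\log\det(I-T)\le\tr T+\|T\|_F^2$. Put $Q=\tr(\Gamma^\circ\widetilde\Gamma^\circ)$. On $\mathcal E$ we have $(\Gamma^\circ)^2\preceq B\Gamma+I$, so on $\mathcal E\cap\widetilde{\mathcal E}$
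\[
\|\Gamma^\circ\widetilde\Gamma^\circ\|_F^2\le\tr\{(B\Gamma+I)(B\widetilde\Gamma+I)\}\le B^2(Q+4n).
\]
The power of the determinant is therefore at most
\[
\exp\{\lambda\max(Q,0)+2(\lambda B)^2n/p\}\le(1+e^{\lambda Q})\exp(C\log^2p).
\]
It remains to bound $\E\,e^{\lambda Q}\mathbf 1_{\mathcal E\cap\widetilde{\mathcal E}}$.

Sort the indices into $k^2$ cells according to $(a_i,\tilde a_i)$. Then $Q$ is a sum over cells. A cell with $N$ indices contributes $\omega'T\omega-\tr T$, where $\omega_i=\epsilon_i\tilde\epsilon_i$ are independent signs and $T$ is the Gram matrix of the vectors $\zeta_i\otimes\tilde\zeta_i$. These vectors have norm at most one.

The contribution is zero if $N\le1$. If $\lambda N\le1/4$, comparison of the signs with Gaussian variables gives
\[
\E_\omega e^{\lambda(\omega'T\omega-\tr T)}\le\det(I-2\lambda T)^{-1/2}e^{-\lambda\tr T}\le e^{2\lambda^2N^2}.
\]
In every case the contribution is at most $N^2\le NB$ on $\mathcal E$. The average over the signs is thus at most $\prod_{\rm cells}e^{\psi(N)}$, where
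\[
\psi(N)=\begin{cases}4\lambda^2N(N-1),&N\le1/(4\lambda),\\ \lambda BN,&N>1/(4\lambda).\end{cases}
\]

The cell counts are multinomial. They are distributed as independent Poisson variables of mean $\nu=n/k^2$, conditioned on an event of probability at least $1/(3\sqrt n)$. In the first range $\psi\le1/4$, so $e^\psi\le1+2\psi$. For such a Poisson variable, therefore,
\[
\E e^{\psi(N)}\le1+8\lambda^2\nu^2+\sum_{N>1/(4\lambda)}\Big(\frac{e\nu\,e^{\lambda B}}{N}\Big)^N .
\]
In the last sum the bracket is at most $2e\lambda Bk^{-3/4}\le1/2$. The sum is hence at most $2^{1-1/(4\lambda)}\le k^{-2}$. Multiplying over the cells gives
\[
\E\,e^{\lambda Q}\mathbf 1_{\mathcal E\cap\widetilde{\mathcal E}}\le3\sqrt n\,\exp\{2(\lambda B)^2+1\}.
\]
This proves (\ref{crude}).

\medskip
\noindent{\bf From moments to total variation.} Here
\[
\rho=O\big(\sqrt{k\log k/p}+\sqrt{\log k/k}\big)=O(p^{-\varepsilon}),
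\]
so Proposition \ref{low} applies. Let $j_0=\lceil\log^3p\rceil$ and $R^*=\sum_{j\le j_0}R_j$. Then $\|R^*-1\|\to0$, and $\|R_j\|\le8^{-j}$ for $j\le j_0$.

Let $f_\theta$ be the density of the measure $\P_\theta(X\in\cdot\,,\mathcal E)$. It suffices to show that $\|f_1-f_0\|_1\to0$. Put $H=\Phi_1^{\mathcal E}-R^*\Phi_0^{\mathcal E}$. By (\ref{crude}) and Lemma \ref{fock}(a), for $j>j_0$,
\[
\|H_j\|\le\Lambda4^{-j}+\sum_{i\le j_0}2^j\,8^{-i}\Lambda\,4^{-(j-i)}\le3\Lambda2^{-j}.
\]
These terms sum to at most $3\Lambda2^{-j_0}$, which tends to zero.

The series $\Phi_1-R^*\Phi_0$ has no terms of degree at most $2j_0$. In those degrees, $H$ therefore agrees with $(\Phi_1^{\mathcal E}-\Phi_1)-R^*(\Phi_0^{\mathcal E}-\Phi_0)$. The exponent in (\ref{mgf}) has Fock norm at most $n\sqrt p$, so Lemma \ref{fock}(a) gives
\[
\|\Phi^{\mathcal E}_{\theta,j}-\Phi_{\theta,j}\|\le\P_\theta(\mathcal E^c)\,(2n\sqrt p)^j .
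\]
Consequently $\sum_{j\le j_0}\|H_j\|\le\exp(C\log^4p-c\,p^{3\varepsilon})\to0$. We have shown that $\|H\|\to0$.

The Fourier transform of $f_\theta$ is $\Phi_\theta^{\mathcal E}(i\omega)e^{-\|\omega\|_F^2}$. Comparing Fourier transforms gives
\[
f_1-f_0=(R^*-1)(-\partial)f_0+H(-\partial)\varphi_2 .
\]
Since $\sigma_0^2\ge1$, the density $f_0$ is the convolution of $\varphi_1$ with a measure of mass at most one. Lemma \ref{fock}(b) now gives
\[
\|f_1-f_0\|_1\le\|R^*-1\|+\|H\|\to0.\qquad\qed
\]

\section{Conclusions}

We have found the minimax rate for the noise variance in the high-dimensional nonlinear factor model for all $d\ne4\beta$. Sample eigenvalues do not carry enough information to attain it. When $d>2\beta$, a search for nearly dependent observations already improves on every spectral estimator, and when $d>4\beta$ it is minimax optimal up to a constant. When $d<4\beta$, the optimal rate is beyond the reach of low-degree polynomials.

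Three points remain open. At $d=4\beta$ our bounds differ by a factor $(\log p)^{1/4}$. The estimators are tuned using $\beta$ and $d$. Finally, Theorem \ref{T3} is a statement about polynomials; it is evidence, and not a proof, that no polynomial-time algorithm does better.

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Aronow, P. M. and Lopatto, P. (2026). Nearly-minimax variance estimation under rough random design. arXiv:2607.13170.

Banks, J., Moore, C., Vershynin, R., Verzelen, N. and Xu, J. (2018). Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. \emph{IEEE Trans. Inform. Theory} 64.

Cai, T. T., Levine, M. and Wang, L. (2009). Variance function estimation in multivariate nonparametric regression with fixed design. \emph{J. Multivariate Anal.} 100.

Cai, T. T. and Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.} 39.

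Chatterjee, S. (2015). Matrix estimation by universal singular value thresholding. \emph{Ann. Statist.} 43.

Even, B., Giraud, C. and Verzelen, N. (2024). Computation-information gap in high-dimensional clustering. arXiv:2402.18378.

Feng, Y. (2023). Optimal estimation of large-dimensional nonlinear factor models. arXiv:2311.07243.

Gao, C., Lu, Y. and Zhou, H. H. (2015). Rate-optimal graphon estimation. \emph{Ann. Statist.} 43.

Hsieh, J.-T., Kane, D. M., Kothari, P. K., Li, J., Mohanty, S. and Tiegel, S. (2026). Rigorous implications of the low-degree heuristic. arXiv:2601.05850.

Janson, S. (1997). \emph{Gaussian Hilbert Spaces}. Cambridge University Press.

Kritchman, S. and Nadler, B. (2008). Determining the number of components in a factor model from limited noisy data. \emph{Chemometr. Intell. Lab. Syst.} 94.

Kunisky, D., Wein, A. S. and Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636.

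Laurent, B. and Massart, P. (2000). Adaptive estimation of a quadratic functional by model selection. \emph{Ann. Statist.} 28.

Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields} 113.

Lesieur, T., De Bacco, C., Banks, J., Krzakala, F., Moore, C. and Zdeborov\'a, L. (2016). Phase transitions and optimal algorithms in high-dimensional Gaussian mixture clustering. arXiv:1610.02918.

Munk, A., Bissantz, N., Wagner, T. and Freitag, G. (2005). On difference-based variance estimation in nonparametric regression when the covariate is high dimensional. \emph{J. R. Stat. Soc. B} 67.

Passemier, D., Li, Z. and Yao, J. (2013). On estimation of the noise variance in high-dimensional probabilistic principal component analysis. arXiv:1308.3890.

Rush, C., Skerman, F., Wein, A. S. and Yang, D. (2023). Is it easier to count communities than find them? arXiv:2212.10872.

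Schramm, T. and Wein, A. S. (2022). Computational barriers to estimation from low-degree polynomials. \emph{Ann. Statist.} 50.

Shen, Y., Gao, C., Witten, D. and Han, F. (2020). Optimal estimation of variance in nonparametric regression with random design. \emph{Ann. Statist.} 48.

Shen, Z. (2026). A statistical theory for blind denoising: minimax estimation of the noise level from a single sample. arXiv:2609.33008.

Tipping, M. E. and Bishop, C. M. (1999). Probabilistic principal component analysis. \emph{J. R. Stat. Soc. B} 61.

Ulfarsson, M. O. and Solo, V. (2008). Dimension estimation in noisy PCA with SURE and random matrix theory. \emph{IEEE Trans. Signal Process.} 56.

Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.

Yalcin, I. and Amemiya, Y. (2001). Nonlinear factor analysis as a statistical method. \emph{Statist. Sci.} 16.

\endgroup
\end{document}
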